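\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\sM}{\mathsf M}
\newcommand{\sd}{\mathsf d}
\newcommand{\eps}{\epsilon}
\newcommand{\dn}{{\downarrow}}
\newcommand{\up}{{\uparrow}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Corner flip dynamic of square ice]{Corner flip dynamic of square ice,\\ stochastic heat equation and Gaussian free field}
\author{Claude}
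\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the corner flip dynamic on integer height functions in a planar domain with flat boundary values. Its reversible measure is square ice, the six-vertex model with equal weights. We prove that the stationary fluctuations converge under diffusive scaling to the additive stochastic heat equation, with a strictly positive mobility given by the Green--Kubo variational formula. In particular, the height function of square ice converges to the Gaussian free field in every bounded Lipschitz domain. The proof does not use the Bethe ansatz. It rests on an exact random walk representation of covariances, built from tower moves.
\end{abstract}

\maketitle
\tableofcontents

\section{Model and main results}

\subsection{Discrete dynamic in two dimensions}
Call a site $x\in\Z^2$ even or odd according to the parity of $x_1+x_2$. A \emph{height function} is a map $h:\Z^2\to\Z$, even at even sites, such that $|h(x)-h(y)|=1$ for all neighbours $x\sim y$. Fix a bounded Lipschitz domain $D\subset\R^2$. For $\eps\in(0,1]$, let $\Lambda$ consist of the sites of $\eps^{-1}D$ and of the odd sites adjacent to them. Let $\cX$ be the finite set of height functions that, outside $\Lambda$, equal $0$ at even sites and $1$ at odd sites. The outer boundary of $\Lambda$ is even, so the boundary value is zero.

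We study the Markov process on $\cX$ given by
\begin{equation}\label{dynamic}
dh_t(x)=\tfrac12\Delta h_{t-}(x)\,1\{|\Delta h_{t-}(x)|=4\}\,dN_t(x),\qquad x\in\Lambda,
\end{equation}
where $\Delta h(x)=\sum_{y\sim x}(h(y)-h(x))$ and the $N(x)$ are independent Poisson processes of rate one. Each local minimum or maximum is flipped at rate one. The uniform measure $\PP$ on $\cX$ is reversible. It is known as \emph{square ice} \cite{Lieb}, or as the uniform graph homomorphism into $\Z$. We start the process from $\PP$ and set
\[
X^\eps_t(\varphi):=\eps^2\sum_x\varphi(\eps x)\,h_{\eps^{-2}t}(x),\qquad \varphi\in C_0(D).
\]
Here $C_0(D)$ is the space of continuous functions on $\R^2$ that vanish outside $D$. We write $X^\eps(\varphi)$ for the same expression as a function on $\cX$.

Each row of $h$ is a one-dimensional corner flip interface, for which the two adjacent rows act as hard walls. For one interface above a fixed wall, the stationary fluctuations converge to the reflected stochastic heat equation. This was proved by Etheridge and Labb\'e \cite{EL} on a segment and by Faug\`ere and Labb\'e \cite{FL} on the half-line; see \cite{FO} for continuous heights. The model \eqref{dynamic} has an unbounded number of such interfaces, in contact at a positive density of sites. Two difficulties appear: the contacts renormalise the coefficients of the limit, and the scaling limit of the invariant measure is itself an open problem.

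Let us recall earlier work on both. Spohn \cite{Spohn} predicted that rough reversible interfaces fluctuate according to the stochastic heat equation. This is a theorem for real heights with a strictly convex potential \cite{NS,GOS}. For interfaces with hard constraints we refer to the survey \cite{Ton}, to \cite{LT,AT} for hydrodynamics and mixing of lozenge tilings, and to \cite{CGT}, where the analogous limit is conjectured for the bead model. For \eqref{dynamic}, polynomial mixing goes back to \cite{LRS,RT}. On the static side, square ice is delocalised \cite{CPST}, with logarithmic variance \cite{DHLRR}. Convergence to the Gaussian free field is known for dimers \cite{Kenyon}, for small perturbations of dimers \cite{GMT}, and for the full-plane six-vertex model with weights $a=b=1$, $\sqrt3\le c\le2$ \cite{DKLM}. Square ice is the case $c=1$, which these results do not cover.

\subsection{Stochastic heat equation}
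Let $(\varphi_n)$ be an orthonormal basis of Dirichlet eigenfunctions of $D$, with $-\Delta\varphi_n=\lambda_n\varphi_n$. Since $D$ is Lipschitz, these functions belong to $C_0(D)$ and span a dense subspace of it. Given $\mu,\sigma^2>0$ and a space-time white noise $\dot W$, consider
\begin{equation}\label{SHE}
\partial_tX=\frac{\mu}{\sigma^2}\Delta X+\sqrt{2\mu}\,\dot W\quad\text{in }D,\qquad X=0\quad\text{on }\partial D.
\end{equation}
For the stationary solution, the $X_t(\varphi_n)$ are independent stationary Ornstein--Uhlenbeck processes with rates $\mu\lambda_n/\sigma^2$ and variances $\sigma^2/\lambda_n$. At a fixed time, $X_t$ is the Gaussian free field with covariance $\sigma^2(-\Delta)^{-1}$.

\subsection{From the semimartingale equation to the mobility}
Let $\theta_x$ flip the height at $x$ if $x$ is a local extremum, and do nothing otherwise. Let $U_x$ be the event that $x$ is a local minimum, and put
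\[
\delta_xv:=v\circ\theta_x-v,\qquad d_xv:=1_{U_x}\delta_xv,\qquad \cE(v):=\eps^{-2}\sum_{x\in\Lambda}\E|d_xv|^2 .
\]
The generator is $L=\sum_{x\in\Lambda}\delta_x$, and $\cE$ is the Dirichlet form of $\eps^{-2}L$. The drift of $X^\eps_t(\varphi)$ is
\[
2\sum_x\varphi(\eps x)\big(1\{x\text{ is a local minimum}\}-1\{x\text{ is a local maximum}\}\big).
\]
In one dimension the bracket is proportional to the discrete Laplacian. Here no summation by parts is available, and the field has to be corrected by local functions.

A function is \emph{local} if it depends on finitely many increments of $h$. We write $\tau_xF(h):=F(h(x+\cdot))$. Let $\pi$ be the ergodic Gibbs measure of slope zero on increments, recalled in Section \ref{prelim}. The \emph{mobility} is defined by the Green--Kubo variational formula
\begin{equation}\label{mobility}
\mu:=\inf_{F\text{ local}}\pi\big[(2\cdot1_{U_0}+\sd F)^2\big],\qquad \sd F:=\sum_xd_0\tau_xF .
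\end{equation}

\subsection{Main results}

\begin{theorem}\label{main}
The mobility $\mu$ is strictly positive. There is $\sigma^2\in(0,\infty)$, independent of $D$, such that for all $\psi_1,\dots,\psi_k\in C_0(D)$,
\[
\big(X^\eps_t(\psi_1),\dots,X^\eps_t(\psi_k)\big)_{t\ge0}\xrightarrow[\eps\to0]{\mathcal L}\big(X_t(\psi_1),\dots,X_t(\psi_k)\big)_{t\ge0}
\]
in the Skorokhod space, where $X$ is the stationary solution of \eqref{SHE}.
\end{theorem}

\begin{theorem}\label{static}
The height function of square ice converges to the Gaussian free field. That is, for every $\psi\in C_0(D)$, the variable $X^\eps(\psi)$ converges in law, together with its variance, to a centred Gaussian variable of variance $\sigma^2\langle\psi,(-\Delta)^{-1}\psi\rangle$.
\end{theorem}

The constant $\sigma^2$ is given by the variational formula \eqref{sigma}. Its predicted value is $6/\pi$, which we do not prove. Tilted boundary values and the full plane are not treated.

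Let us describe the proof. Luby, Randall and Sinclair \cite{LRS} introduced an auxiliary dynamic, which moves whole towers of cubes and does not expand the volume between ordered configurations. Our main observation is that its gradients solve the equation of a \emph{symmetric} Markov chain on the set of moves (Proposition \ref{bochner}). This is a discrete counterpart of the Helffer--Sj\"ostrand representation \cite{HS}, obtained from a Bochner identity in the spirit of \cite{BCDP}. As in the work of Naddaf and Spencer \cite{NS}, we then homogenise this chain. It is not uniformly elliptic, but a reflection argument shows that its degeneracies are rare enough. The outcome is an approximate Gaussian integration by parts formula (Proposition \ref{IBP}), which gives Theorem \ref{static}. To return to single flips we need a description of closed forms, as in Varadhan's non-gradient method \cite{Var}. We obtain it from a Perron--Frobenius argument, with no spectral gap estimate. Tightness follows from the Lyons--Zheng decomposition, as in \cite{EL,FL}.

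\section{Preliminaries: invariant measure and local limit}\label{prelim}

Constants in $\lesssim$ do not depend on $\eps$ or on the site. Random variables have \emph{bounded moments} if each of their $L^q$ norms, $q<\infty$, is bounded in this sense. We write $B_r:=[-r,r]^2\cap\Z^2$.

\subsection{Reflection estimates}
Let $\ell_x$ be the largest length of a horizontal or vertical segment that starts at $x$ and along which $h$ is monotone. The next proof uses the reflection of level components, as in \cite{BHM}.

\begin{lemma}\label{reflection}
If $x,y$ are joined by a straight segment in $\Lambda$, then $\E(h(x)-h(y))^2\le|x-y|$. Moreover there is $c_0>0$ such that
\begin{equation}\label{tail}
\PP(\ell_x\ge r)\lesssim e^{-c_0r^2},\qquad x\in\Z^2,\ r\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
An odd site outside $\Lambda$ has all its neighbours at height $0$, so it can only be an endpoint of a monotone segment. We may therefore replace the heights at these sites, within a large box, by independent signs. Identify the even sites outside $\Lambda$ to a single vertex. Then $h$ is a uniform homomorphism from a finite graph to $\Z$, modulo constants. Reflecting $h$ about a level $n$ on some connected components of $\{h\ne n\}$ gives another homomorphism, and leaves these components unchanged.

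Let $x=x_0,x_1,\dots$ be the sites of the segment, and fix a positive value of $h(x_j)-h(x_0)$. If the next step is up, reflect the component of $\{h\neq h(x_j)\}$ that contains $x_{j+1}$. This component does not contain $x_0$. We obtain an injection into the configurations with the same value whose next step is down. With the symmetric statement for negative values, this gives $\E[(h(x_j)-h(x_0))(h(x_{j+1})-h(x_j))]\le0$. The first claim follows.

Next fix a pattern of increments on a rectangle $B$, and suppose that it takes at least three height values. Let $n+1$ be the maximum of $h$ on $B$. Reflect about $n$ the components of $\{h\ne n\}$ that contain a site of $B$ at height $n+1$. This is an injection from the given pattern to a fixed pattern with one value fewer. By iteration, the given pattern is at most as likely as a pattern with two values. In the latter, the $N$ odd interior sites of $B$ can be flipped independently. Hence \emph{every pattern on $B$ has probability at most $2^{-N}$.}

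Take $B$ with $r+1$ columns and $s+1$ rows, where $s=\lfloor\delta r\rfloor$. If $h$ increases along the bottom row, then the $j$-th row above it has at most $j$ down steps. There are at most $(2e^{rH(\delta)})^s$ such patterns, where $H$ is the entropy function, while $N\ge\lfloor(r-1)(s-1)/2\rfloor$. Choosing $\delta$ small enough that $H(\delta)<\frac14\log2$ proves \eqref{tail}.
\end{proof}

\subsection{Local limit}
A law on increments is \emph{Gibbs} if, given the increments outside a finite box, it is uniform on the compatible configurations. We use the following result of Sheffield \cite[Theorems 6.3.1 and 9.1.1]{Sheffield}.

\begin{theorem}\label{sheffield}
There is exactly one Gibbs law $\pi$ on increments that is invariant and ergodic under even translations and satisfies $\pi[h(x)-h(0)]=0$ for all even $x$.
\end{theorem}

By uniqueness, $\pi$ is invariant under all translations and symmetries of $\Z^2$.

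\begin{lemma}\label{LLN}
Let $K$ be a closed square in $D$, and let $x$ be uniform in $\eps^{-1}K\cap\Z^2$. The law of the increments of $h(x+\cdot)$ converges to $\pi$. For $F$ local and $\psi\in C_0(D)$,
\[
\eps^2\sum_x\psi(\eps x)\tau_xF\longrightarrow\pi[F]\int\psi\qquad\text{in }L^2(\PP).
\]
\end{lemma}

\begin{proof}
Any limit point is a translation invariant Gibbs law. Its ergodic components under even translations are Gibbs, and they have slope zero by the first bound of Lemma \ref{reflection}. So the limit is $\pi$. For the second claim, replace $F$ by its average over $B_R$, let $\eps\to0$, and then let $R\to\infty$ using the ergodic theorem.
\end{proof}

In particular \eqref{tail} holds under $\pi$. We will also apply Lemma \ref{LLN} to variables that are not local, but that become local when long monotone segments are discarded. The error of this truncation is uniformly small in every $L^q$, by \eqref{tail}.

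\section{A random walk representation}

\subsection{Cubes and towers}
A \emph{cube} is a pair $p=(x,k)$ with $k+x_1+x_2$ odd; $x$ is its site and $k$ its level. Order the cubes by $(x,k)\le(x',k')$ if $k'-k\ge|x-x'|_1$. We say that $(x',k+1)$ \emph{covers} $(x,k)$ when $x\sim x'$. We identify $h$ with the ideal (down-set) $I=\{(x,k):k<h(x)\}$. Flipping a local minimum adds one cube. Let $\cP$ be the set of cubes that belong to some but not all elements of $\cX$. It consists of the $(x,k)$ with $x\in\Lambda$ and $|k|<\operatorname{dist}_1(x,\Lambda^c)$.

A \emph{tower} is a set $C=\{(x+je,k+j):0\le j<n\}$, with $n\ge1$ and $e$ a unit lattice vector. It has a bottom cube, a top cube and an axis. A single cube is regarded as having both axes. Accordingly we put $\nu_C=2$ if $|C|=1$ and $\nu_C=1$ otherwise.

A \emph{move} is a pair $\alpha=(I,C)$ such that $C$ is a tower disjoint from $I$ and $I\cup C$ is an ideal. Its tail is $\alpha^-=I$, its head is $\alpha^+=I\cup C$, and $x_\alpha$ is the site of its bottom cube. We write $C_\alpha=C$, $\nu_\alpha=\nu_C$ and $m_\alpha=\nu_C|C|$. In finite volume we only keep the moves whose tail and head are in $\cX$. Let $\sM_x(h)$ be the set of moves with tail $h$ and $x_\alpha=x$, and let
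\[
m_x:=\sum_{\alpha\in\sM_x(h)}m_\alpha,\qquad \bar m:=\pi[m_0].
\]
A tower can only be added or removed along a monotone segment, so $m_x$ has bounded moments. By \eqref{tail} local minima exist $\pi$-almost surely, so $\pi(U_0)>0$ and $\bar m>0$.

For a function $F$ on $\cX$ and functions $\omega,\zeta$ of moves, define
\begin{gather*}
\partial F(\alpha):=\frac{F(\alpha^+)-F(\alpha^-)}{|C_\alpha|},\qquad
\dv\omega(I):=\sum_{\alpha^-=I}\nu_\alpha\omega(\alpha)-\sum_{\alpha^+=I}\nu_\alpha\omega(\alpha),\\
(\omega,\zeta)_m:=\frac1{|\cX|}\sum_\alpha m_\alpha\omega(\alpha)\zeta(\alpha),\qquad \|\omega\|_q:=\big(\eps^2(1,|\omega|^q)_m\big)^{1/q}.
\end{gather*}
Then $\E[F\dv\omega]=-(\partial F,\omega)_m$. The operator $\cT:=\dv\partial$ generates an irreducible reversible chain on $\cX$, which adds or removes a tower $C$ at rate $\nu_C/|C|$. Let $V(I):=|I\cap\cP|$, so that $\partial V=1$. The next lemma is a precise form of the volume estimate of \cite{LRS}.

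\begin{lemma}\label{volume}
Let $(I,\{p\})$ be a move, with $p$ at site $x$. To each neighbour $y$ of $x$ one can associate a tower with an end at $y$, which can be added to $I\cup\{p\}$ or removed from $I$ in the whole plane, in such a way that $\cT V(I)-\cT V(I\cup\{p\})$ is the number of these four towers whose sites are not all in $\Lambda$.
\end{lemma}

\begin{proof}
Count towers together with their axis, and ignore $\Lambda$ for the moment. Let $n_y$ be the number of towers that can be added with top at site $y$, minus the number that can be removed with bottom at site $y$. We claim that $n_y=\frac12\Delta h(y)$.

Let $s_1,s_2\in\{-1,0,1\}$ be half the horizontal and vertical second differences of $h$ at $y$. If a horizontal tower with top at $y$ can be added, then $s_2=1$ and $s_1\ge0$. Conversely, suppose that $s_2=1$ and $s_1=0$. The lower horizontal neighbour of $y$ is then also a vertical local minimum. Descending along the row until we reach a local minimum of $h$, we find exactly one such tower. If $s_1=s_2=1$, the only such tower is the single cube. By symmetry,
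\[
n_y=1_{\{s_2=1,\,s_1\ge0\}}+1_{\{s_1=1,\,s_2\ge0\}}-1_{\{s_2=-1,\,s_1\le0\}}-1_{\{s_1=-1,\,s_2\le0\}}=s_1+s_2 ,
\]
which is the claim.

Now add $p$. A tower $C$ that could be added can still be added, unless $p$ is its bottom. In that case, if $C\ne\{p\}$, pair it with $C\setminus\{p\}$, keeping the axis. The latter has just become addable, has the same top, and has its sites in $\Lambda$ if and only if $C$ does. Pair the removable towers in the symmetric way. The cube $p$ itself changes $n_x$ by $-4$. Every other tower whose status changes and which is unpaired either becomes addable or ceases to be removable, so it increases one $n_y$ by $1$. But $\frac12\Delta h$ changes by $-4$ at $x$, by $+1$ at each neighbour of $x$, and nowhere else. So there is exactly one unpaired tower for each neighbour. Finally, $\cT V$ is the same signed count of towers, restricted to those with sites in $\Lambda$.
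\end{proof}

\subsection{A Bochner identity}
We write $\nabla\omega(\alpha,\beta):=\omega(\beta)-\omega(\alpha)$.

\begin{proposition}\label{bochner}
There are symmetric weights $c(\alpha,\beta)\ge0$ such that the quadratic form
\[
Q(\omega):=\frac1{|\cX|}\Big(\frac12\sum_{\alpha,\beta}c(\alpha,\beta)\nabla\omega(\alpha,\beta)^2+\sum_\alpha\kappa(\alpha)\omega(\alpha)^2\Big),
\]
with $\kappa(\alpha):=\nu_\alpha(\cT V(\alpha^-)-\cT V(\alpha^+))\ge0$, satisfies for all $F$ and $\zeta$
\begin{equation}\label{HS}
Q(\partial F,\zeta)=\E[\cT F\,\dv\zeta]=-(\partial\cT F,\zeta)_m .
\end{equation}
Call $(\alpha,\beta)$ a \emph{link} if $c(\alpha,\beta)>0$. The following hold.
\begin{enumerate}[(a)]
\item Let $\alpha=(I,C)$ and $\beta=(I\triangle C',C)$ be moves whose tails differ by adding or removing a tower $C'$. Then $c(\alpha,\beta)=m_\alpha\nu_{C'}/|C'|$. We call this an \emph{environment link}.
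\item Every other link is \emph{close}. This means that it is determined, up to a bounded number of choices, by two moves with a common endpoint whose towers $C_1,C_2$ overlap or touch. It only involves cubes of $C_1\cup C_2$, its tails differ by at most two moves, and its weight is $\lesssim|C_1|+|C_2|$. We call $|C_1|+|C_2|$ its \emph{size}.
\item If $(I,C)$ is a move with $|C|\ge2$ and bottom $p$, then $c((I,C),(I,\{p\}))\ge1/|C|$. If $C=\{p,p'\}$, then also $c((I,C),(I\cup\{p\},\{p'\}))\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the symmetric matrix of the form $\sum_I(\dv\omega(I))^2$. Its entry at $\alpha\ne\beta$ is $+\nu_\alpha\nu_\beta$ if the moves have the same tail or the same head. It is $-\nu_\alpha\nu_\beta$ if they are consecutive, and zero otherwise. We remove the positive entries by adding squares of linear forms that vanish on gradients.

A \emph{cell} will be a pair of directed paths of moves, each of length at most two, with the same endpoints. Let $R(\omega)$ be the sum of $|C_\alpha|\omega(\alpha)$ along the first path minus the same sum along the second. Then $R(\partial F)=0$. The off-diagonal entries of $R^2$ are negative, except between the two moves of one path.

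Let $(I,C)$ and $(I,C')$ be distinct moves. A cube of $C$ other than the bottom covers exactly one cube outside $I$, namely its predecessor in $C$. The same holds for $C'$. So, up to exchanging $C$ and $C'$, exactly one of the following cases occurs. We list the paths from $I$ by their successive towers.
\begin{itemize}
\item \emph{Square}: $C\cap C'=\emptyset$. The paths are $(C,C')$ and $(C',C)$. The weight is $\nu_C\nu_{C'}/(|C||C'|)$.
\item \emph{Triangle}: $C$ is an initial segment of $C'$. With $C''=C'\setminus C$, the paths are $(C,C'')$ and $(C')$. The weight is $\nu_C\nu_{C''}/(|C||C''|)$.
\item \emph{Kite}: $C=\{p\}\cup B$ and $C'=\{p\}\cup B'$, where the nonempty towers $B,B'$ leave the common bottom $p$ in different directions. The paths are $(C,B')$ and $(C',B)$. The weight is $1/(|C||C'|)$.
\end{itemize}
Pairs of moves with the same head are treated by the symmetry $h\mapsto-h$. They give the same squares and triangles, and new \emph{mirror kites}. Define $|\cX|\,Q$ as $\sum_I(\dv\omega(I))^2$ plus the sum over all cells, each taken once, of the weight times $R^2$. Then \eqref{HS} holds.

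We check that the off-diagonal entries are nonpositive. For two moves with the same tail, the positive entry is cancelled exactly by their square or their kite. In a triangle it becomes
\begin{equation}\label{triangle}
\nu_C-\nu_C\nu_{C''}|C'|/|C''|\le-\nu_C|C|/|C''|.
\end{equation}
Moves with the same head are symmetric. It remains to consider consecutive moves, with towers $C_1$ and then $C_2$. If they form a path of a square or of a triangle, that cell adds exactly $\nu_{C_1}\nu_{C_2}$ to their entry. A kite adds $|B'|/|C'|<1$ or $|B|/|C|<1$, and likewise for a mirror kite. So it suffices to show that they form a path of at most one cell. In a square, no cube of $C_2$ covers a cube of $C_1$. In the other cells exactly one such covering occurs:
\begin{itemize}
\item in a triangle, the bottom of $C_2$ covers the top of $C_1$;
\item in a kite, the bottom of $C_2$ covers the bottom of $C_1$, and $|C_1|\ge2$;
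\item in a mirror kite, the top of $C_2$ covers the top of $C_1$, and $|C_2|\ge2$.
\end{itemize}
These situations exclude each other, and each determines the cell.

Let $-c(\alpha,\beta)$ be the off-diagonal entries. Taking $F=V$ in \eqref{HS} shows that the row sums are $\kappa(\alpha)$. They are nonnegative by Lemma \ref{volume}, applied to the cubes of $C_\alpha$ one at a time. This gives the stated expression for $Q$. Opposite sides of squares give (a). Any other link lies in a cell that is not a square, or joins consecutive moves whose towers touch. This gives (b). Finally, (c) follows from \eqref{triangle} and its mirror image.
\end{proof}

The same rules define $c$ in the whole plane. For a link with given towers, $c$ is a local function of the configuration. Adding or removing a given tower preserves both $\PP$ and $\pi$. Hence, by (b) and \eqref{tail}, for every $q$,
\begin{equation}\label{close}
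\sum_{\alpha\in\sM_x(h)}\ \sum_{\beta:\,(\alpha,\beta)\text{ close}}c(\alpha,\beta)\,\mathrm{size}(\alpha,\beta)^q\quad\text{has bounded moments}.
\end{equation}

\subsection{Moving a marked cube}\label{moving}
The weights $c$ are degenerate, since a given site need not carry any move. We therefore extend functions of moves to all sites. For a cube $p$, let $\dn p$ and $\up p$ be the sets of cubes $\le p$ and $\ge p$. Put
\[
I^p:=(I\cup\dn p)\setminus\up p .
\]
Then $(I^p,\{p\})$ is a move, and it stays in $\cX$ if $I\in\cX$ and $p\in\cP$. For $x\in\Lambda$, let $p_x:=(x,h(x)+1)$ if this cube is in $\cP$, and $p_x:=(x,h(x)-1)$ otherwise. Define
\[
\tilde\omega(x):=\omega(I^{p_x},\{p_x\})\quad(x\in\Lambda),\qquad\tilde\omega(x):=0\quad(x\notin\Lambda).
\]
If $x\in\Lambda$ is a local minimum, then $I^{p_x}=I$.

\begin{lemma}\label{paths}
There are variables $W_x$ with bounded moments and, for each $\omega$, variables $\Gamma_x\ge0$ with $\sum_x\E\Gamma_x\lesssim Q(\omega)$, such that for all $x'\sim x$ and $\alpha\in\sM_x(h)$,
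\[
|\tilde\omega(x')-\tilde\omega(x)|\le W_x\Gamma_x^{1/2},\qquad|\omega(\alpha)-\tilde\omega(x)|\le W_x\Gamma_x^{1/2}.
\]
\end{lemma}

\begin{proof}
The second bound follows from Proposition \ref{bochner}(c) and $|C_\alpha|\le\ell_x+1$. For the first, suppose that $x,x'\in\Lambda$. The levels of $p_x$ and $p_{x'}$ differ by one. This is clear if the same sign is used at both sites. If the minus sign is used at $x'$ only, then $h(x')$ is maximal and $h(x)$ is not, so $h(x)=h(x')-1$ and the claim holds again. Exchanging $x$ and $x'$ if needed, we assume that $p':=p_{x'}$ covers $p:=p_x$.

Put $I_1:=(I\cup\dn p')\setminus\up p$. Then $I^p\subset I_1$ and $I_1\cup\{p\}\subset I^{p'}$. We join $(I^p,\{p\})$ to $(I^{p'},\{p'\})$ in three stages.
\begin{enumerate}
\item Add the cubes of $I_1\setminus I^p$ one by one, by increasing level and then in lexicographic order. The cube $p$ remains addable, so these steps are environment links.
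\item Pass from $(I_1,\{p\})$ to $(I_1\cup\{p\},\{p'\})$ through $(I_1,\{p,p'\})$.
\item Add the cubes of $I^{p'}\setminus(I_1\cup\{p\})$ in the same way, keeping $p'$ marked.
\end{enumerate}
All these ideals lie in $\cX$, and all these links have weight at least $1/2$.

The ideals along the path differ from $I$ only within $S:=(\dn p'\setminus I)\cup(\up p\cap I)$. The first part of $S$ is empty, or consists of one cube at each site $y$ such that $h(y)=h(x')-|y-x'|_1$. If $y$ is such a site, so is every site of the rectangle spanned by $y$ and $x'$. These sites therefore lie in $x'+B_{\ell_{x'}}$, and they meet each row in an interval. The second part of $S$ has the symmetric description around $x$.

Put $r:=1+\max(\ell_x,\ell_{x'})$. The path has $O(r^2)$ steps. Given $p$, $p'$ and $r$, there are at most $e^{O(r\log(r+1))}$ possibilities for $S$. Moreover $I$ can be recovered from $S$, $p$, $p'$, one link of the path and the position of that link in the path. So a given link is used by at most $e^{O(r\log(r+1))}$ triples $(I,x,x')$ with a given value of $r$.

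Let $\Gamma$ be $e^{-r^{3/2}}$ times the sum of $(\nabla\omega)^2$ along the path. Summing over $r$ shows that $\sum_{x\sim x'}\E\Gamma\lesssim Q(\omega)$. By Cauchy--Schwarz, $|\tilde\omega(x')-\tilde\omega(x)|\lesssim re^{r^{3/2}/2}\,\Gamma^{1/2}$. The prefactor has bounded moments by \eqref{tail}.

If $x\in\Lambda$ and $x'\notin\Lambda$, then $\kappa(I^{p_x},\{p_x\})\ge1$ by Lemma \ref{volume}. We use this term of $Q$ in place of the path, with the same count of preimages.
\end{proof}

\begin{corollary}\label{poincare}
For all $\omega$ and $F$,
\begin{equation}\label{gradbound}
\eps^2\sum_{x\sim x'}\E\Big|\frac{\tilde\omega(x')-\tilde\omega(x)}{\eps}\Big|^{3/2}\lesssim Q(\omega)^{3/4},\qquad
\Var F\lesssim\eps^{-4}\|\partial F\|_4^2 .
\end{equation}
In particular, $\E X^\eps(\psi)^2\lesssim\|\psi\|_\infty^2$ for $\psi\in C_0(D)$.
\end{corollary}

\begin{proof}
Only $O(\eps^{-2})$ sites contribute, so the first bound follows from Lemma \ref{paths} and H\"older's inequality. The discrete Poincar\'e inequality for functions that vanish outside $\Lambda$ then gives $\eps^2\sum_x\E|\tilde\omega(x)|^{3/2}\lesssim Q(\omega)^{3/4}$. Using the second bound of Lemma \ref{paths}, the moments of $m_x$ and H\"older's inequality again, we get $\|\omega\|_{4/3}\lesssim Q(\omega)^{1/2}$.

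Write $F-\E F=-\cT u$. By \eqref{HS}, $Q(\partial u)=\Var F$. Therefore
\[
\Var F=(\partial F,\partial u)_m\le\eps^{-2}\|\partial F\|_4\|\partial u\|_{4/3}\lesssim\eps^{-2}\|\partial F\|_4(\Var F)^{1/2}.
\]
Finally, $X^\eps(\psi)$ is centred by symmetry, and $|\partial X^\eps(\psi)|\le2\eps^2\|\psi\|_\infty$.
\end{proof}

\section{Homogenisation and integration by parts}

Decompose each move into single flips, from the bottom of its tower to the top. On $U_x$, let $J_x(h)$ be the sum of $\nu_\alpha$ over the moves $\alpha$ that pass through the flip of $h$ at $x$. Put $J_x=0$ off $U_x$. These variables have bounded moments, and $\pi[J_0]=\bar m$. The goal of this section is the following formula.

\begin{proposition}\label{IBP}
There is $\sigma^2\in(0,\infty)$, independent of $D$, with the following property. If $v=v^\eps$ satisfies $\E|v|^2+\cE(v)\lesssim1$, then for every $n$
\[
\E\big[v\,X^\eps(\varphi_n)\big]=\frac{\sigma^2}{2\bar m\lambda_n}\sum_x\varphi_n(\eps x)\,\E[J_x\,d_xv]+o(1).
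\]
\end{proposition}

\subsection{The homogenised coefficient}
We work in the whole plane, under $\pi$. A function of moves or of links is \emph{covariant} if it is unchanged by translations and by adding a constant to heights and levels. The \emph{type} of a move or of a link records the positions of the cubes involved, relative to the bottom cube of its first move. A covariant function is \emph{local} if it vanishes for all but finitely many types and depends on finitely many increments. Let $\LL$ be the Hilbert space of covariant functions $G$ of links with
\[
\|G\|^2:=\frac12\,\pi\Big[\sum_{\alpha\in\sM_0(h)}\sum_\beta c(\alpha,\beta)G(\alpha,\beta)^2\Big]<\infty .
\]
Sums over links can be re-indexed freely, because $\pi$ is invariant under translations and tower moves. Let $\LL_0$ be the closure of $\{\nabla g:g\text{ local}\}$. The displacement $z(\alpha,\beta):=x_\beta-x_\alpha$ has its components in $\LL$, by \eqref{close}.

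Call $G\in\LL$ a \emph{cocycle} if, almost surely, it sums to zero along every closed path of links. In the whole plane we always take $p_x=(x,h(x)+1)$. For $i=1,2$, let $s_i(G)$ be the expectation of the sum of $G$ along the path of Lemma \ref{paths} from site $0$ to site $e_i$. The proof of that lemma shows that this sum is integrable, and that the \emph{slope} $s=(s_1,s_2)$ is continuous on $\LL$. By stationarity $s$ vanishes on $\LL_0$, and clearly $s(\xi\cdot z)=\xi$.

\begin{lemma}\label{weyl}
Every cocycle of slope zero belongs to $\LL_0$.
\end{lemma}

The proof is given in Appendix \ref{appendix}. The quadratic form $\xi\mapsto\inf_{G\in\LL_0}\|\xi\cdot z+G\|^2$ is invariant under the symmetries of the square, so it equals $\bar a|\xi|^2$ for some $\bar a$. The continuity of $s$ gives $\bar a>0$. We define
\begin{equation}\label{sigma}
\sigma^2:=\frac{4\bar m^2}{\bar a},\qquad\bar a=\inf_{g\text{ local}}\|z_1+\nabla g\|^2 .
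\end{equation}
By Lemma \ref{weyl},
\begin{equation}\label{lower}
\|G\|^2\ge\bar a\,|s(G)|^2\qquad\text{for every cocycle }G .
\end{equation}

\subsection{Convergence of the resolvent}
Fix $\varphi=\varphi_n$ and $\lambda=\lambda_n$, and put $b:=\bar a\lambda/\bar m$. For $\psi\in C_0(D)$, let $\psi^\eps(\alpha)$ be the average of $\psi(\eps x)$ over the sites of $C_\alpha$. Thus $\partial X^\eps(\psi)=2\eps^2\psi^\eps$. Define $u$ and $\omega$ by
\begin{equation}\label{resolvent}
u-\eps^{-2}\cT u=(1+b)X^\eps(\varphi),\qquad\omega:=\frac{\partial u}{2\eps^2}.
\end{equation}

\begin{lemma}\label{homog}
We have $|\omega|\le(1+b)\|\varphi\|_\infty$ and $\|\omega-\varphi^\eps\|_2\to0$.
\end{lemma}

\begin{proof}
By \eqref{HS}, $Q(\omega,\zeta)+\eps^2(\omega-(1+b)\varphi^\eps,\zeta)_m=0$ for all $\zeta$. Since $c$ and $\kappa$ are nonnegative, the maximum principle gives the first claim. Also, $\omega$ minimises
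\[
\mathcal I_\eps(\zeta):=Q(\zeta)+\|\zeta-(1+b)\varphi^\eps\|_2^2 ,
\]
so $Q(\omega)\le\mathcal I_\eps(0)\lesssim1$. We compare $\mathcal I_\eps$ with
\[
\mathcal I(w):=\bar a\int|\nabla w|^2+\bar m\int(w-(1+b)\varphi)^2,\qquad w\in H^1_0(D),
\]
whose minimiser is $\varphi$.

\emph{Upper bound.} Let $\psi\in C_c^\infty(D)$ and $\delta>0$. Choose local $g_1,g_2$ such that $\|\xi\cdot(z+\nabla g)\|^2\le(\bar a+\delta)|\xi|^2$ for all $\xi$, and set
\[
\zeta(\alpha):=\psi(\eps x_\alpha)+\eps\sum_i\partial_i\psi(\eps x_\alpha)g_i(\alpha).
\]
Along an environment link, $\nabla\zeta=\eps\sum_i\partial_i\psi(\eps x_\alpha)\nabla g_i$, and this vanishes for all but finitely many types. Along a close link, $\nabla\zeta=\eps\sum_i\partial_i\psi(\eps x_\alpha)(z_i+\nabla g_i)+O(\eps^2\,\mathrm{size}^2)$. By Lemma \ref{volume}, $\kappa(\alpha)\le8|C_\alpha|$, and $\kappa(\alpha)\zeta(\alpha)^2$ vanishes unless a tower of length of order $\eps^{-1}$ is involved. So \eqref{tail}, \eqref{close} and Lemma \ref{LLN} give
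\begin{equation}\label{limsup}
\limsup\mathcal I_\eps(\zeta)\le\mathcal I(\psi)+\delta\int|\nabla\psi|^2,\qquad\|\zeta-\psi^\eps\|_2\to0 .
\end{equation}

\emph{Lower bound.} We work along subsequences. By \eqref{gradbound}, the bounded functions $y\mapsto\E\tilde\omega(\lfloor y/\eps\rfloor)$ converge in $L^1$ to some $w\in W^{1,3/2}(\R^2)$ that vanishes outside $\bar D$. Let $K$ be a closed square in $D$. Let $Q_K$ be the part of $Q(\omega)$ that comes from the links $(\alpha,\beta)$ with $\eps x_\alpha\in K$. For local $H\in\LL$, consider
\[
\frac{\eps}{2|K|}\sum_{x\in\eps^{-1}K}\E\sum_{\alpha\in\sM_x(h)}\sum_\beta c(\alpha,\beta)H(\alpha,\beta)\nabla\omega(\alpha,\beta).
\]
By Cauchy--Schwarz and Lemma \ref{LLN}, this is at most $(\|H\|+o(1))(Q_K/|K|)^{1/2}$ in absolute value. After extraction it therefore converges, for every local $H$, to $\langle G_K,H\rangle$, where $G_K\in\LL$ and $|K|\,\|G_K\|^2\le\liminf Q_K$.

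The function $G_K$ is a cocycle. Indeed, fix a closed path of links with given types, and test the sum along it against a local function. For $\nabla\omega$ the result is zero. Re-indexing each link by its own first move shifts $\eps^{-1}K$ by a bounded amount, and the resulting error tends to zero by Cauchy--Schwarz.

The same re-indexing applies to the paths of Lemma \ref{paths} with $r\le r_0$. For small $\eps$, these paths are the same in $\eps^{-1}K$ as in the whole plane. By the bounds of that lemma, the paths with $r>r_0$ contribute an amount that tends to zero as $r_0\to\infty$, uniformly in $\eps$. Hence
\[
s_i(G_K)=\lim\frac{\eps}{|K|}\sum_{x\in\eps^{-1}K}\E[\tilde\omega(x+e_i)-\tilde\omega(x)]=\frac1{|K|}\int_K\partial_iw .
\]
Apply \eqref{lower}, sum over finitely many disjoint squares, and let the squares become small and exhaust $D$. We obtain $\liminf Q(\omega)\ge\bar a\int|\nabla w|^2$. In particular $w\in H^1_0(D)$, since $D$ is Lipschitz.

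Next let $\psi\in C_c^\infty(D)$. By Lemma \ref{paths},
\[
\eps^2(\omega,\psi^\eps)_m=\eps^2\sum_x\psi(\eps x)\E[m_x\tilde\omega(x)]+o(1).
\]
By \eqref{gradbound}, we may replace $\tilde\omega(x)$ by its average over $x+B_R$, for fixed $R$. Transfer this average to $m_x$, and use Lemma \ref{LLN} and the boundedness of $\omega$. Letting $R\to\infty$, we see that the limit is $\bar m\int\psi w$. By duality,
\[
\liminf\|\omega-(1+b)\varphi^\eps\|_2^2\ge\bar m\int(w-(1+b)\varphi)^2 .
\]
Altogether, $\liminf\mathcal I_\eps(\omega)\ge\mathcal I(w)\ge\mathcal I(\varphi)$.

\emph{Conclusion.} Since $\omega$ is the minimiser, $\|\zeta-\omega\|_2^2\le\mathcal I_\eps(\zeta)-\mathcal I_\eps(\omega)$. Combine this with \eqref{limsup}, and let $\delta\to0$ and $\psi\to\varphi$ in $H^1_0(D)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{IBP}]
By Lemma \ref{homog}, $\|\omega-\varphi^\eps\|_4\to0$. Both $u$ and $X^\eps(\varphi)$ are centred, so \eqref{gradbound} gives $u-X^\eps(\varphi)\to0$ in $L^2$. By \eqref{resolvent}, $-\eps^{-2}\cT u=bX^\eps(\varphi)+o(1)$ in $L^2$. Therefore
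\[
\E[vX^\eps(\varphi)]=\frac2b(\partial v,\omega)_m+o(1)=\frac2b\sum_x\E\Big[d_xv\sum_{\alpha\ni(h,x)}\nu_\alpha\omega(\alpha)\Big]+o(1),
\]
where the inner sum runs over the moves that pass through the flip of $h$ at $x$. We replace $\omega(\alpha)$ by $\varphi(\eps x)$. By Cauchy--Schwarz, the square of the error is at most a constant times
\[
\cE(v)\;\eps^2\sum_x\E\Big[J_x\sum_{\alpha\ni(h,x)}\nu_\alpha|\omega(\alpha)-\varphi(\eps x)|^2\Big].
\]
The part where $J_x\le N$ tends to zero, by Lemma \ref{homog}, \eqref{tail} and the uniform continuity of $\varphi$. The rest is uniformly small for large $N$, since $\omega$ is bounded and $J_x$ has bounded moments. Finally, $2/b=\sigma^2/(2\bar m\lambda)$.
\end{proof}

\section{Closed forms for the corner flip dynamic}

Let $\mathcal H$ be the space of $f\in L^2(\pi)$ that vanish off $U_0$, and write $f_x:=\tau_xf$. Call $f$ \emph{closed} if
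\[
\delta_yf_0=\delta_0f_y\quad\text{on }U_0\cap U_y,\qquad\text{for all }|y|_1\ge2 .
\]
Let $\mathcal K$ be the space of closed elements, and let $\mathcal K_0$ be the closure of $\{\sd F:F\text{ local}\}$. Flips at non-adjacent sites commute, so $\mathcal K_0\subset\mathcal K$ and $1_{U_0}\in\mathcal K$. In this section we prove the following.

\begin{proposition}\label{closed}
We have $\mu>0$, and every $f\in\mathcal K$ satisfies $\pi[f^2]\ge\mu\,\big(\pi[fJ_0]/(2\bar m)\big)^2$.
\end{proposition}

For $F$ local and an eigenfunction $\varphi$, let $F^\eps$ be the function $\eps^2\sum_x\varphi(\eps x)\tau_xF$ minus its mean. By Lemma \ref{LLN} and the uniform continuity of $\varphi$,
\begin{equation}\label{corrector}
\E(F^\eps)^2\to0,\qquad d_xF^\eps=\eps^2\big(\varphi(\eps x)\,\tau_x\sd F+o(1)\big)\quad\text{uniformly}.
\end{equation}

\begin{lemma}\label{dimension}
The orthogonal complement of $\mathcal K_0$ in $\mathcal K$ has dimension at most one.
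\end{lemma}

\begin{proof}
For a unit lattice vector $e$, let $T_ef:=1_{U_0}\,f_e\circ\theta_0$. Its adjoint on $\mathcal H$ is $T_e^*f=1_{U_0}\,f_{-e}\circ\theta_{-e}$. On local elements of $\mathcal H$, define
\[
A:=2-\sum_{|y|_1\ge2}\delta_y-\sum_e(T_e+T_e^*).
\]
The first sum is the generator of a finite range particle system with bounded rates, which preserves $U_0$. By \cite[Theorem I.3.9]{Liggett}, the local functions form a core for it in the uniform norm, so it is essentially self-adjoint on them in $\mathcal H$. The remaining terms are bounded. Hence $A$ is essentially self-adjoint.

Let $g\in\mathcal H$ be local, so that $\sd(\delta_0g)=1_{U_0}\sum_y\delta_0\delta_yg_y$. The term $y=0$ equals $2g$. On $U_0$, a neighbour $e$ of the origin is not a local minimum, and after the flip at $0$ it is not a local maximum. So the term $y=e$ equals $-T_eg-T^*_{-e}g$. For $|y|_1\ge2$, the operators $\delta_0$ and $\delta_y$ are self-adjoint and commute. Moreover $\pi[1_{U_y}\delta_yf\,\delta_yg]=-\pi[f\delta_yg]$. Expanding the product on the right below and using translation invariance, we get for all $f\in\mathcal H$
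\begin{equation}\label{hodge}
\pi[fAg]=\pi[f\,\sd(\delta_0g)]+\frac12\sum_{|y|_1\ge2}\pi\big[1_{U_0\cap U_y}(\delta_yf_0-\delta_0f_y)(\delta_yg_0-\delta_0g_y)\big].
\end{equation}
All sums here are finite. We also have
\[
\pi[g\,\sd(\delta_0g)]=\sum_y\pi[\delta_0g\,\delta_yg_y]=\lim_{R\to\infty}|B_R|^{-1}\pi\Big[\Big(\sum_{y\in B_R}\delta_yg_y\Big)^2\Big]\ge0 .
\]
Hence $A\ge0$. If $f\in\mathcal K$ is orthogonal to $\mathcal K_0$, then \eqref{hodge} vanishes for all local $g$, so $f\in\ker A$. It remains to show that $\dim\ker A\le1$.

Otherwise, $\ker A$ contains a nonzero real $f$ of mean zero. The operators $T_e$ preserve positivity, so the quadratic form of $A$ does not increase when $f$ is replaced by $|f|$. Since $A\ge0$, it follows that $|f|\in\ker A$, and hence $f^+\in\ker A$. Test the equation $Af^+=0$ against $\zeta=1_{U_0}(1-f^+/t)^+$, which is in the form domain, and let $t\downarrow0$. The term $2\pi[f^+\zeta]$ tends to zero. All the other terms are nonpositive, so each tends to zero. Therefore the set $B=\{f>0\}$ is almost surely invariant under each $\theta_y$ with $|y|_1\ge2$, and under the transitions that define $T_e$ and $T_e^*$.

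View $1_B$ as a covariant function of moves with a single cube. It is then constant along the three stages of the paths in Lemma \ref{paths}. So its extension $\tilde1_B(x)$ does not depend on $x$. By ergodicity it is almost surely constant, and on $U_0$ it equals $1_B$. This contradicts the fact that $f$ takes both signs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{closed}]
Apply Proposition \ref{IBP} to $v=F^\eps$. By \eqref{corrector} and Lemma \ref{LLN}, we get $\pi[J_0\,\sd F]=0$. So $J_0$ is orthogonal to $\mathcal K_0$. Since $\pi[J_01_{U_0}]=\bar m>0$, we have $1_{U_0}\notin\mathcal K_0$, which means that $\mu>0$. By Lemma \ref{dimension}, every $f\in\mathcal K$ lies in $2\beta1_{U_0}+\mathcal K_0$ for some $\beta\in\R$. Then $\pi[fJ_0]=2\beta\bar m$, and $\pi[f^2]\ge\mu\beta^2$ by \eqref{mobility}.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{static}]
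By Corollary \ref{poincare} and density, we may take $\psi=\sum_nc_n\varphi_n$ to be a finite sum. Put $Y:=X^\eps(\psi)$ and $\varsigma^2:=\sigma^2\sum_nc_n^2/\lambda_n$. We have $d_xY=2\eps^2\psi(\eps x)1_{U_x}$. Proposition \ref{IBP} with $v=Y$, together with Lemma \ref{LLN}, gives $\E Y^2\to\varsigma^2$.

Now take $v=e^{itY}$, so that $d_xv=2it\eps^2\psi(\eps x)1_{U_x}v+O(\eps^4)$. The same two results give
\[
\E[Ye^{itY}]=it\varsigma^2\,\E[e^{itY}]+o(1).
\]
The variables $Y$ are bounded in $L^2$. So the characteristic function $\phi$ of any limit point solves $\phi'(t)=-t\varsigma^2\phi(t)$, and the limit is Gaussian with variance $\varsigma^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Positivity of $\mu$ is part of Proposition \ref{closed}.

\emph{Tightness.} Let $\psi\in C_0(D)$. The Dynkin martingale of $X^\eps_t(\psi)$ has jumps $O(\eps^2)$, and its bracket grows at a rate at most $4\eps^2\sum_x\psi(\eps x)^2\lesssim1$. So it is tight, with continuous limit points. The same holds for the time-reversed process. By the Lyons--Zheng decomposition \cite{LZ}, the increments of $X^\eps_t(\psi)$ are half the difference of the increments of these two martingales. With Corollary \ref{poincare}, this shows that $X^\eps(\psi)$ is tight with continuous limit points. By that corollary and density, it remains to identify the limit for finitely many eigenfunctions.

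\emph{The drift.} Fix $\varphi=\varphi_n$ and $\lambda=\lambda_n$. Put $Y:=X^\eps(\varphi)$ and $\gamma:=\mu\lambda/\sigma^2$. Let $v$ solve $v-\eps^{-2}Lv=(1+\gamma)Y$. It minimises
\[
\mathcal J(v):=\cE(v)+\E v^2-2(1+\gamma)\E[vY],
\]
and $\E v^2+\cE(v)\lesssim1$. For $F$ local, put $v_F:=Y+F^\eps$ and $\mu_F:=\pi[(2\cdot1_{U_0}+\sd F)^2]$. By \eqref{corrector}, Lemma \ref{LLN} and Theorem \ref{static},
\begin{equation}\label{Jupper}
\mathcal J(v_F)\longrightarrow\mu_F-\mu-(1+\gamma)\sigma^2/\lambda .
\end{equation}

For the matching lower bound, extract a subsequence along which $\E[vY]\to\beta\sigma^2/\lambda$ for some $\beta$. Then $\liminf\E v^2\ge\beta^2\sigma^2/\lambda$. For local $g\in\mathcal H$, the sum $\sum_x\varphi(\eps x)\E[g_x\,d_xv]$ is at most $\cE(v)^{1/2}(\pi[g^2]^{1/2}+o(1))$ in absolute value. After a further extraction it converges to $\pi[fg]$, where $f\in\mathcal H$ and $\pi[f^2]\le\liminf\cE(v)$.

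For non-adjacent sites $x,y$ we have $\delta_yd_xv=\delta_xd_yv$ on $U_x\cap U_y$. This identity passes to the limit, because $\varphi$ is uniformly continuous and vanishes on $\partial D$. So $f$ is closed. By truncation the convergence extends to $g=J_0$, and Proposition \ref{IBP} then gives $\pi[fJ_0]=2\bar m\beta$. Proposition \ref{closed} yields $\liminf\cE(v)\ge\mu\beta^2=\gamma\beta^2\sigma^2/\lambda$. Hence
\[
\liminf\mathcal J(v)\ge(1+\gamma)(\beta^2-2\beta)\sigma^2/\lambda\ge-(1+\gamma)\sigma^2/\lambda .
\]
Since $v$ is the minimiser, comparison with \eqref{Jupper} gives
\begin{equation}\label{strong}
\limsup\big(\cE(v-v_F)+\E(v-v_F)^2\big)\le\mu_F-\mu .
\end{equation}
The right side can be made arbitrarily small. So $v=Y+o(1)$ and $\eps^{-2}Lv=-\gamma Y+o(1)$ in $L^2$.

\emph{The noise.} Let $M^{F,n}$ be the Dynkin martingale of $v_F$ for the eigenfunction $\varphi_n$. The martingale of $v-v_F$ has variance $2t\,\cE(v-v_F)$ at time $t$. By Dynkin's formula for $v$, stationarity and \eqref{strong},
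\begin{equation}\label{martingale}
\limsup\E\Big|X^\eps_t(\varphi_n)-X^\eps_0(\varphi_n)+\frac{\mu\lambda_n}{\sigma^2}\int_0^tX^\eps_s(\varphi_n)\,ds-M^{F,n}_t\Big|^2\le2t(\mu_F-\mu).
\end{equation}
The martingales $M^{F,n}$ have jumps $O(\eps^2)$, and their brackets grow at a bounded rate. By \eqref{corrector} and Lemma \ref{LLN}, the bracket of $M^{F,n}$ with $M^{F,k}$ converges in $L^1$ to $2\mu_Ft\int\varphi_n\varphi_k$. By L\'evy's characterisation, any joint limit of these martingales consists of independent Brownian motions of variance $2\mu_F$, independent of the limiting initial values.

Now let $\mu_F\downarrow\mu$ in \eqref{martingale}. For every limit point $X$, the processes
\[
X_t(\varphi_n)-X_0(\varphi_n)+\frac{\mu\lambda_n}{\sigma^2}\int_0^tX_s(\varphi_n)\,ds
\]
are independent Brownian motions of variance $2\mu$, independent of $X_0$. The law of $X_0$ is given by Theorem \ref{static}. So $X$ is the stationary solution of \eqref{SHE}.
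\end{proof}

\appendix

\section{Proof of Lemma \ref{weyl}}\label{appendix}

We use twice the following fact. If a sequence is bounded in $\LL$ and converges in probability on each type of link, then it converges weakly. Recall also that $\LL_0$ is weakly closed.

\subsection{Bounded potentials}
The averaging of conditional expectations in the next proof is borrowed from \cite{GGM}.

\begin{lemma}\label{bounded}
If $g$ is a bounded covariant function of moves and $\nabla g\in\LL$, then $\nabla g\in\LL_0$.
\end{lemma}

\begin{proof}
Let $r:=\lfloor R^{1/5}\rfloor$. For each type of move with $x_\alpha=0$ and $|C_\alpha|\le r$, let $M_s$ be the conditional expectation of $g$ given the increments in $B_s$. Put $M_s=0$ for longer towers. The function $g_R:=R^{-1}\sum_{R<s\le2R}M_s$ is local and bounded by $\|g\|_\infty$. It converges to $g$ almost surely on each type. It therefore suffices to bound $\|\nabla g_R\|$.

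Close links contribute $O(1)$, by \eqref{close}. Consider an environment link given by a tower $C'$, and write $\nabla_{C'}$ for the corresponding difference. The towers with $|C'|>r$ only matter if they meet $B_{2R}$, and their total contribution tends to zero by \eqref{tail}. Assume that $|C'|\le r$.

If $C'$ lies in $B_{s-1}$, then $\nabla_{C'}$ commutes with the conditional expectation. If $C'$ does not meet $B_s$, then $\nabla_{C'}M_s=0$. By Jensen's inequality, these values of $s$ contribute $O(\|\nabla g\|^2)$. For each $C'$ there remain $O(r)$ values of $s$, and for them $\nabla_{C'}M_s=\nabla_{C'}(M_s-M_{s-r-2})$. For each $s$, this case concerns $O(Rr^2)$ towers $C'$. By orthogonality of martingale increments, their total contribution is
\[
\lesssim\frac r{R^2}\,Rr^2\sum_{R<s\le2R}\pi\Big[\sum_{\alpha\in\sM_0(h)}m_\alpha(M_s-M_{s-r-2})^2\Big]\lesssim\frac{r^4}R\longrightarrow0 .\qedhere
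\]
\end{proof}

\subsection{Approximation of a cocycle}
Let $G$ be a cocycle of slope zero. By the paths of Lemma \ref{paths}, all moves with tail $h$ lie in one connected component of the graph of links. On this component write $G=\nabla P$. Differences of $P$ are covariant. Put $P_y(h):=P(I^{p_y},\{p_y\})$.

\smallskip
\emph{Step 1: sublinearity.} The increments $P_{y+e_i}-P_y$ are stationary, integrable and centred. By the ergodic theorem, $(P_{ne_1}-P_0)/n$ converges in $L^1$ to a limit that is invariant under $e_1$. The limit is also invariant under $e_2$, because
\[
(P_{ne_1+e_2}-P_{ne_1})/n-(P_{e_2}-P_0)/n\longrightarrow0\quad\text{in }L^1 .
\]
So it is constant, and hence zero. The same holds in the direction $e_2$. Thus
\begin{equation}\label{sublinear}
\max_{y\in B_{2R}}\pi|P_y-P_0|=o(R).
\end{equation}

\emph{Step 2: the approximation.} Let $\chi_R(y):=R^{-2}(1-|y|_\infty/R)^+$, and let $[t]_R$ be the truncation of $t$ to $[-R,R]$. For $\alpha\in\sM_x(h)$, define $g_R(\alpha):=S(\alpha)/Z_x(h)$, where
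\[
S(\alpha):=\sum_y\chi_R(y-x)\,1_{U_y}(h)\,[P(\alpha)-P_y(h)]_R,\qquad Z_x(h):=1+\sum_y\chi_{4R}(y-x)\,m_y(h).
\]
This function is covariant, and $|g_R|\lesssim R$.

Consider a link with $\alpha\in\sM_x(h)$ and $\beta\in\sM_{x'}(h')$. Call a site \emph{far} if it is at distance more than one from the towers that lead from $h$ to $h'$. Let $\sum^*$ denote the sum over far local minima. Then
\begin{equation}\label{three}
|\nabla g_R(\alpha,\beta)|\lesssim|G(\alpha,\beta)|+\frac1{Z_x(h)}\sum\nolimits^*_y\chi_R(y-x)\,|P_y(h')-P_y(h)|+R\,\Theta ,
\end{equation}
where
\[
\Theta:=\sum_y|\chi_R(y-x')-\chi_R(y-x)|+\sum_{y\text{ not far}}\big(\chi_R(y-x)+\chi_R(y-x')\big)+|Z_{x'}(h')-Z_x(h)| .
\]

\emph{Step 3: $\|\nabla g_R\|$ is bounded.} The first term of \eqref{three} is in $\LL$. We turn to the third. For a close link, $R\Theta$ is bounded by a power of its size times a variable with bounded moments, so \eqref{close} applies. For an environment link given by $C'$, we have $x'=x$. Then $R^2\Theta$ is at most a constant times the sum of two quantities: the number of sites of $x+B_R$ that are not far, and the total weight $m_\alpha$ of the moves based in $x+B_{4R}$ that $C'$ creates or destroys. The towers of these moves touch $C'$. By \eqref{tail}, the sum over $C'$ of $(R^2\Theta)^2$ is therefore bounded by a sum of $O(R^2)$ variables with bounded moments. So $R\Theta$ is bounded in $\LL$.

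We next treat the second term on environment links. For a local minimum $y$, let $\gamma_y$ be the sum of $c\,G^2$ over the environment links at the move $(h,\{p_y\})$. Put $\gamma_y=0$ at other sites. Then $\pi[\gamma_0]\le2\|G\|^2$. By Proposition \ref{bochner}(a), Cauchy--Schwarz and translation invariance, the contribution is
\[
\lesssim\pi\Big[\frac{m_0}{Z_0}\sum_y\chi_R(y)\gamma_y\Big]=\pi\Big[\gamma_0\sum_x\chi_R(x)\frac{m_x}{Z_x}\Big]\lesssim\|G\|^2 .
\]
The last bound holds because $Z_x\gtrsim R^{-2}\sum_{y\in B_R}m_y$ for $x\in B_R$.

It remains to treat the second term on close links. For links of size more than $\log R$, we use $|\nabla g_R|\lesssim R$ and \eqref{tail} in place of \eqref{three}. For the others, Cauchy--Schwarz bounds the square of the second term by a constant times $R^{-2}\sum^*_y|P_y(h')-P_y(h)|^2$. Here $h'$ is obtained from $h$ by at most two moves, so each difference is the sum of $G$ along at most two environment links. A given move is involved in at most $(\log R)^{O(1)}$ close links of this size. The contribution is thus at most $R^{-2}(\log R)^{O(1)}\|G\|^2$.

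\smallskip
\emph{Step 4: convergence.} Fix a type of link. All limits below are in probability. By \eqref{sublinear}, $S(\alpha)$ and $S(\beta)$ are $o(R)$. By the ergodic theorem, $Z_x$ converges to a constant $Z_\infty\ge1$. Also, $R|Z_{x'}(h')-Z_x(h)|$ is tight. Hence $\nabla g_R=(S(\beta)-S(\alpha))/Z_\infty+o(1)$, provided that $S(\beta)-S(\alpha)$ converges, which we now check.

The change of the kernel $\chi_R$ contributes $O(R^{-3})\sum_{y\in x+B_{2R}}|P(\alpha)-P_y|$, which tends to zero by \eqref{sublinear}. The sites that are not far contribute $O(1/R)$. The sum $\sum^*_y|P_y(h')-P_y(h)|^2$ over the whole plane is almost surely finite, since $G\in\LL$. Hence $\sum^*_y\chi_R(y-x)|P_y(h')-P_y(h)|\to0$. Finally, by \eqref{sublinear}, $|P(\alpha)-P_y|\le R/2$ outside a set of sites $y$ of vanishing $\chi_R$-weight. Therefore
\[
S(\beta)-S(\alpha)\longrightarrow\Big(\pi(U_0)\lim_R\sum_y\chi_R(y)\Big)\,G(\alpha,\beta).
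\]
So $\nabla g_R$ converges weakly in $\LL$ to a positive multiple of $G$. Each $\nabla g_R$ lies in $\LL_0$ by Lemma \ref{bounded}, and hence so does $G$.\qed

\end{document}
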